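# Compactified Jacobians are homotopy equivalent to braid varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the compactified Jacobian of every unibranch plane curve singularity is homotopy equivalent to the braid variety of its knot. An equivariant version holds for every reduced plane curve singularity. We deduce the cohomological Oblomkov–Rasmussen–Shende conjecture, in lowest $a$-degree, for all algebraic knots. For torus knots the equivalence matches the perverse and weight filtrations, which proves the homotopy form of the Galashin–Lam $P=W$ conjecture.

## 1. Introduction

Let $f\in\mathbb C\{x\}[y]$ be reduced and monic of degree $n$, with $f(0,y)=y^n$, and suppose the germ $C=\{f=0\}$ is singular. Every reduced plane curve singularity has this form. As $x$ goes round a small circle, the roots $y_i(x)$ trace a positive braid $\beta$. Its closure is the link $K$ of $C$. We compare two spaces attached to $C$.

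The first is algebraic. Let $\mathrm{Gr}_f$ be the affine Springer fibre of fractional ideals of $\mathcal O_C$. If $C$ has $\nu$ branches, their uniformizers generate an action of $\mathbb Z^\nu$, and we put $J=\mathrm{Gr}_f/\mathbb Z^\nu$. For $\nu=1$ this is the *compactified Jacobian*, a projective variety whose dimension is the delta invariant $\delta$.

The second depends only on the braid. For a positive word $\gamma=\sigma_{i_1}\cdots\sigma_{i_\ell}$, let $Y(\gamma)$ be the variety of closed chains $F_0,\dots,F_\ell=F_0$ of complete flags in $\mathbb C^n$ in which $F_{k-1}$ and $F_k$ differ exactly in dimension $i_k$. It is unchanged by braid relations and cyclic rotation. Put $Y=Y(\beta\Delta^2)$, where $\Delta$ is the half twist. For $\nu=1$, the quotient $X=Y/PGL_n$ is smooth and affine of dimension $2\delta$. For $f=y^n-x^m$ with $\gcd(m,n)=1$, it is the positroid Catalan variety $X^\circ_{n,n+m}=\Pi^\circ_{n,n+m}/T$ [STWZ, CGGS].

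**Theorem A.** *If $C$ is unibranch, then $J$ and $X$ are homotopy equivalent. In general, the homotopy quotient of $J$ by $(\mathbb C^*)^\nu$ is homotopy equivalent to the homotopy quotient of $Y$ by $GL_n$.*

Let $C^{[l]}$ be the punctual Hilbert scheme of ideals of colength $l$ in $\mathcal O_C$. Let $\mathcal P_K^{\min}(q,t)$ be the coefficient of the lowest power of $a$ in the Poincaré polynomial of the reduced Khovanov–Rozansky homology of $K$. We use the conventions of [ORS], in which the trefoil has polynomial $a^2q^{-2}+a^2q^2t^2+a^4t^3$. Cohomology has complex coefficients, and $P$ and $W$ denote the perverse and weight filtrations.

**Theorem B.** *If $C$ is unibranch, there is an isomorphism of bigraded rings $\bigoplus \mathrm{Gr}^P_kH^i(J)\cong\bigoplus\mathrm{Gr}^W_{2k}H^i(X)$, and*
$$\mathcal P_K^{\min}(q,t)=q^{-2\delta}(1-q^2)\sum_{l,i}q^{2l}t^i\dim H^i(C^{[l]}).$$

**Theorem C.** *For $f=y^n-x^m$ with $\gcd(m,n)=1$, the equivalence identifies $P_kH^*(J)$ with $W_{2k}H^*(X^\circ_{n,n+m})$. Moreover, the cyclic shift of $X^\circ_{n,n+m}$ is homotopic to the identity.*

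### Previous results

The formula in Theorem B is the lowest $a$-degree part of the conjecture of Oblomkov, Rasmussen and Shende [ORS], in its cohomological form (see [GKS]). Maulik [Ma] proved the Euler characteristic version for all singularities. The refined conjecture was recently obtained for torus knots [OF], building on [KT]. A specialization was known for certain cables [CGHM]. These refined results rest on explicit computations of the knot homology.

A geometric comparison was predicted by Shende, Treumann and Zaslow [STZ] and by Trinh [Tr]. Galashin and Lam conjectured that $X^\circ_{n,n+m}$ deformation retracts to $J$ with $P=W$ [GL, Conjecture 1.21]. For homogeneous affine Springer fibres, [BBMY] identifies the cohomology with that of a moduli space of connections, and conjectures the comparison with flags. Yost-Wolff [YW] proved that the cyclic shift acts trivially on cohomology and suggested that a homotopy should explain this.

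To my knowledge, Theorems A and C were open even for general torus knots, and Theorem B was open beyond torus knots.

### Scope

Theorem B uses one very recent result, the splitting of the perverse filtration in the preprint [MD]. Theorems A and C do not use it. Neither does the consequence that $\mathcal P_K^{\min}(1,t)$ is the Poincaré polynomial of $J$ for every algebraic knot.

The original conjecture in [ORS] uses virtual Poincaré polynomials. By Theorem B, its lowest $a$-degree part for knots is equivalent to the purity of $H^*(C^{[l]})$, which I do not prove. I do not treat higher $a$-degrees, and I construct a homotopy equivalence rather than an embedding of $J$ in $X$.

### Method

Given a holomorphic matrix $A(x)$ with characteristic polynomial $f$, solve $\Psi'=\lambda A\Psi$ for large $\lambda$. Around a circle, record the flags of subspaces most contracted by $\Psi$. They nearly form a point of $Y$.

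Conversely, a point of $Y$ defines a Hermitian metric along a circle. Factor it as $\Psi^*\Psi$ with $\Psi$ holomorphic. Then $\lambda^{-1}\Psi'\Psi^{-1}$ is automatically bounded, and its characteristic polynomial tends to $f$.

We show that these constructions are inverse up to homotopy. Estimates up to factors $e^{o(\lambda)}$ suffice, so no global moduli space or torus action is needed. This coarse view of WKB asymptotics is inspired by [KNPS], and the use of boundary factorization by [Do].

## 2. Flags and their model metrics

Write $D_R=\{|x|<R\}$. Let $\mathcal A(R)$ be the space of holomorphic $n\times n$ matrix functions on $D_R$, with locally uniform convergence. Let $\mathcal A_f(R)$ be the subset with characteristic polynomial $f$. For invertible matrices put
$$|g|=\log\max(\|g\|,\|g^{-1}\|),\qquad d(g,g')=|g'g^{-1}|.$$
Then $d$ is a right-invariant pseudometric, and $d(g,g')\le c$ if and only if $e^{-2c}g^*g\le g'^*g'\le e^{2c}g^*g$.

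Asymptotic notation involving $\lambda$ refers to a sequence with $\lambda\to+\infty$, whose index we suppress. A statement that holds eventually along every such sequence holds uniformly. All maps and homotopies in §§2–5 are equivariant for $U(n)$, which acts on matrices by conjugation.

### 2.1. Sectors

On the universal cover of a small punctured disc, put
$$q_i=\int_0^x y_i\,dx,\qquad Q=\mathrm{diag}(q_1,\dots,q_n).$$
Going once round the origin replaces $Q$ by $wQw^{-1}$, for a permutation matrix $w$. As $x\to0$, we have $q_i=o(|x|)$ and $q_i-q_l\sim c_{il}x^{m_{il}}$, with $c_{il}\ne0$ and $m_{il}>1$.

A direction $\theta$ is *Stokes* for $(i,l)$ if $\mathrm{Re}(c_{il}e^{\mathrm i m_{il}\theta})=0$. Along any direction that is Stokes for no pair, the numbers $\mathrm{Re}\,q_i$ are strictly ordered near $0$.

Write $\log x=s+\mathrm i\theta$ and fix $\theta_0$. Choose small positive numbers $\tau,\kappa,R_0$, in this order, with $e^{\kappa/\tau}<2$. We can arrange that on the region $|\theta-\theta_0|\le\kappa$, $0<|x|\le2R_0$, each $u=\mathrm{Re}(q_i-q_l)$ with $i\ne l$ has the following property.

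- **(a)** If $\theta_0$ is not Stokes for $(i,l)$, the derivatives $(\partial_s+t\partial_\theta)u$ for $|t|\le\tau$ all have the same strict sign.
- **(b)** If $\theta_0$ is Stokes for $(i,l)$, the derivatives $(\partial_\theta+t\partial_s)u$ for $|t|\le1/\tau$ all have the same strict sign $\varepsilon$. Also $\partial_su>0$ on the edge $\theta=\theta_0+\varepsilon\kappa$.

In case (b) the leading term of $u$ is $\varepsilon|c_{il}|e^{m_{il}s}\sin m_{il}(\theta-\theta_0)$, so it suffices to take $\tan(m_{il}\kappa)<\tau$.

By compactness, choose increasing non-Stokes directions $\phi_j$ with $\phi_{j+N}=\phi_j+2\pi$, and closed sectors $S_j$ slightly wider than $[\phi_{j-1},\phi_j]$. We require that $S_j$ lies in one of the regions above and contains at most one Stokes direction, located in $(\phi_{j-1},\phi_j)$. Let $<_j$ be the order on the indices given by increasing $\mathrm{Re}\,q_i$ along $\phi_j$.

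Shrink $R_0$ so that the following hold for $0<|x|\le2R_0$. The roots are distinct. The order of the $\mathrm{Re}\,q_i$ on $S_j\cap S_{j+1}$ is $<_j$. Every inequality common to $<_{j-1}$ and $<_j$ holds throughout $S_j$.

### 2.2. The variety $Y$

For $g\in GL_n$, let $\mathrm{Fl}_j(g)$ be the flag spanned successively by the columns of $g^{-1}$, taken in the order $<_j$. The pairs $(\mathrm{Fl}_{j-1}(g),\mathrm{Fl}_j(g))$ form a $GL_n$-orbit $O_j$, and
$$Y=\{(F_j)_{j\in\mathbb Z/N}:(F_{j-1},F_j)\in O_j\text{ for all }j\}.$$
Indeed, $q_i-q_l\sim x(y_i-y_l)/m_{il}$, so the $q_i$ trace the same braid as the $xy_i$. Read from a small positive angle, this braid is $\beta\Delta^2$. Between $\phi_{j-1}$ and $\phi_j$, two strands cross at most once, and positively. So that part of the braid is the positive lift of the permutation labelling $O_j$.

The variety $Y$ is smooth. Chains of type $\beta$ with free ends form a smooth variety, and $\Delta^2$ asks for one more flag opposite to both ends.

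Call $g$ *adapted* to $F\in Y$ on $S_j$ if $(F_{j-1},F_j)=(\mathrm{Fl}_{j-1}(g),\mathrm{Fl}_j(g))$. Put
$$\mu(F)=\max_j\min\{|g|:g\text{ is adapted to }F\text{ on }S_j\}.$$
This function is continuous, proper and $U(n)$-invariant, and $e^\mu$ is semialgebraic. A sequence $(F,\lambda)$ is *moderate* if $\mu(F)=o(\lambda)$.

Embed tuples of flags in a Euclidean space by their orthogonal projectors. Let $\overline Y$ be the compact set defined by the conditions $(F_{j-1},F_j)\in\overline{O_j}$. It contains $Y$ as an open subset.

Let $\mathcal T$ be the interior of the set of points that have a unique nearest point in $\overline Y$, with that point lying in $Y$. Since $Y$ is smooth, $\mathcal T$ is a semialgebraic neighbourhood of $Y$. Nearest-point projection is a continuous retraction $\mathrm{pr}:\mathcal T\to Y$. Positive semialgebraic functions of one variable decay at most polynomially [BCR, §2.6]. Hence there is a constant $p$ such that, for all $F\in Y$,
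$$\text{the ball of radius }e^{-p(1+\mu(F))}\text{ about }F\text{ lies in }\mathcal T.\tag{1}$$

### 2.3. The model metric

Let $x\in S_j$, and let $g$ be adapted to $F$ on $S_j$. For $a\in\mathbb R$ put
$$V_a(x)=\mathrm{span}\{g^{-1}e_i:\mathrm{Re}\,q_i(x)\le a\}.$$
Two adapted matrices differ by a matrix that is triangular for both $<_{j-1}$ and $<_j$. So this filtration is independent of $g$. It is also independent of $j$.

Let $H_F(x)$ be the Hermitian matrix with this spectral filtration. If $\Pi_V$ denotes orthogonal projection to $V$, then
$$H_F(x)=\int_{\mathbb R}\bigl(1_{a>0}-\Pi_{V_a(x)}\bigr)\,da.$$
Thus $H_F(x)$ is continuous in $(F,x)$, has eigenvalues $\mathrm{Re}\,q_i(x)$, and vanishes at $x=0$. We have
$$d\bigl(e^{\lambda H_F(x)},e^{\lambda Q(x)}g\bigr)\le|g|+\log n\qquad(x\in S_j).\tag{2}$$
To see this, order the indices by increasing $\mathrm{Re}\,q_i(x)$ and write $g=bu$, with $b$ upper triangular and $u$ unitary. Then $H_F=u^{-1}(\mathrm{Re}\,Q)u$. Conjugation by $e^{\lambda\mathrm{Re}\,Q}$ does not increase the absolute value of any entry of $b^{\pm1}$, which gives (2).

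## 3. From matrices to flags

Let $\Psi_A$ be the solution of $\Psi'=\lambda A\Psi$ with $\Psi(0)=1$. The next lemma is an application of the classical method of progressive paths.

**Lemma 1.** *Let $R\le R_0$, and suppose $A\to A_\infty\in\mathcal A_f(2R)$ in $\mathcal A(2R)$ as $\lambda\to\infty$. Then there are constant matrices $g_j$ with $|g_j|=o(\lambda)$ such that*
$$d(\Psi_A,e^{\lambda Q}g_j)=o(\lambda)\quad\text{uniformly on }S_j\cap\overline D_R.$$

*Proof.* Take the region of §2.1 containing $S_j$, and fix a small $\rho>0$. In the coordinates $(s,\theta)$, let $\Sigma$ be the hexagon obtained from the rectangle $[\log\rho,\log R]\times[\theta_0-\kappa,\theta_0+\kappa]$ by adding two tips. The tips lie on $\theta=\theta_0$, at distance $\kappa/\tau$ to the left and right of the rectangle. The hexagon lies over $D_{2R}$.

For $i\ne l$ there is a vertex $x_{il}$ from which every point of $\Sigma$ can be reached by a path of bounded length along which $\mathrm{Re}(q_i-q_l)$ strictly decreases. In case (a), use straight segments from the appropriate tip. In case (b), start at $(\log R,\theta_0+\varepsilon\kappa)$, follow that side of the boundary to the required value of $s$, and then move vertically. By compactness, the same paths work for small $C^1$ perturbations of the $q_i$. Choose the points $x_{ii}$ arbitrarily.

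Near $\Sigma$ write $A=G_0\Lambda G_0^{-1}$, with $G_0^{\pm1}$ holomorphic and convergent, and with diagonal $\Lambda\to Q'$. Choose the off-diagonal matrix $B$ so that $[\Lambda,B]$ is the off-diagonal part of $G_0^{-1}G_0'$. The substitution $\Psi=G_0(1+B/\lambda)\Xi$ gives
$$\Xi'=(\lambda\widetilde Q'+E)\Xi,$$
where $\widetilde Q$ is diagonal, $\widetilde Q\to Q$, and $E=O(1/\lambda)$.

The matrix $\Xi=(1+\xi)e^{\lambda\widetilde Q}$ is a solution provided that
$$\xi_{il}(x)=\int_{x_{il}}^x e^{\lambda(\tilde q_{il}(x)-\tilde q_{il}(x'))}\bigl(E(1+\xi)\bigr)_{il}(x')\,dx',\qquad\tilde q_{il}=\tilde q_i-\tilde q_l.$$
Along the chosen paths the exponential has modulus at most $1$. So the right side is a contraction on matrix functions continuous on $\Sigma$ and holomorphic inside. Its fixed point is $O(1/\lambda)$. Therefore
$$\Psi_A=Ge^{\lambda\widetilde Q}g\quad\text{on }\Sigma,\tag{3}$$
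where $g$ is constant and $G$ converges to an invertible matrix of eigenvectors of $A_\infty$.

On $\overline D_\rho$, both $|\Psi_A|$ and $|e^{\lambda Q}|$ are at most $c\rho\lambda$, with $c$ independent of $\rho$. Evaluating (3) at $|x|=\rho$ gives $|g|\le(2c\rho+o(1))\lambda$. Hence $d(\Psi_A,e^{\lambda Q}g)\le(4c\rho+o(1))\lambda$ on all of $S_j\cap\overline D_R$. Now let $\rho\to0$ sufficiently slowly. ∎

If $\Psi$ has distinct singular values, let $\mathrm{sf}(\Psi)$ be the eigenflag of $\Psi^*\Psi$, ordered by increasing eigenvalue. Put $x_j=Re^{\mathrm i\phi_j}$. Let $2c_R$ be the smallest gap between the numbers $\mathrm{Re}\,q_i(x_j)$, over all $j$. If $|g|=o(\lambda)$ and $d(\Psi,e^{\lambda Q(x_j)}g)=o(\lambda)$, then
$$\mathrm{dist}\bigl(\mathrm{sf}(\Psi),\mathrm{Fl}_j(g)\bigr)=O(e^{-c_R\lambda}).\tag{4}$$
Indeed, let $d_1<\dots<d_n$ be those real parts. The singular values of $\Psi$ are $e^{\lambda(d_k+o(1))}$. A unit vector in the $k$-dimensional step of $\mathrm{Fl}_j(g)$ is stretched by at most $e^{\lambda(d_k+o(1))}$. So its component orthogonal to the $k$-dimensional step of $\mathrm{sf}(\Psi)$ is at most $e^{\lambda(d_k-d_{k+1}+o(1))}$.

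Wherever the right side makes sense, define
$$\mathsf S_{R,\lambda}(A)=\mathrm{pr}\bigl((\mathrm{sf}\,\Psi_A(x_j))_j\bigr)\in Y.$$
This is continuous in $(A,\lambda)$ on its open domain.

**Lemma 2.** *There is $r\in(0,R]$, depending only on $f$, the sectors and $R$, with the following property. In the situation of Lemma 1, $F=\mathsf S_{R,\lambda}(A)$ is eventually defined, the sequence $(F,\lambda)$ is moderate, and*
$$d(\Psi_A,e^{\lambda H_F})=o(\lambda)\quad\text{uniformly on }\overline D_r.$$

*Proof.* Put $\widehat F_j=\mathrm{sf}\,\Psi_A(x_j)$. By (4), the pair $(\widehat F_{j-1},\widehat F_j)$ is within $O(e^{-c_R\lambda})$ of $(\mathrm{Fl}_{j-1}(g_j),\mathrm{Fl}_j(g_j))\in O_j$. Let $F$ be a point of $\overline Y$ nearest to $\widehat F$. The Łojasiewicz inequality [BCR, §2.6] gives $\mathrm{dist}(F,\widehat F)=O(e^{-2c\lambda})$, where $0<c\le c_R/2$ is independent of the sequence.

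The matrix $g_j$ acts on flags with Lipschitz constant $e^{o(\lambda)}$. So $g_j(F_{j-1},F_j)\in\overline{O_j}$ is within $O(e^{-c\lambda})$ of the fixed pair $(\mathrm{Fl}_{j-1}(1),\mathrm{Fl}_j(1))$. An orbit is open in its closure, and the orbit map has smooth local sections. Hence there is $u_j=1+O(e^{-c\lambda})$ such that $u_jg_j$ is adapted to $F$ on $S_j$.

Thus $F\in Y$ and $(F,\lambda)$ is moderate. By (1), $\widehat F\in\mathcal T$ eventually, so $F=\mathrm{pr}\,\widehat F$.

Choose $r$ so that $|q_i|\le c/4$ on $\overline D_r$. There $e^{\lambda Q}u_je^{-\lambda Q}\to1$. The last assertion now follows from Lemma 1 and (2). ∎

In particular, every compact subset of $\mathcal A_f(2R)$ has a neighbourhood in $\mathcal A(2R)$ on which $\mathsf S_{R,\lambda}$ is defined for all sufficiently large $\lambda$.

## 4. From flags to matrices

Fix $r\le R_0$. Let $h$ be a smooth loop of positive definite matrices on $|x|=r$. By the Iwasawa decomposition for loop groups [PS, Theorem 8.1.1], there is a unique factorization
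$$h=\Psi^*\Psi$$
with $\Psi$ holomorphic on $D_r$, smooth and invertible on $\overline D_r$, and $\Psi(0)$ positive definite. The factor depends continuously on $h$ in the $C^\infty$ topology. Put
$$\mathsf A(h,\lambda)=\lambda^{-1}\Psi'\Psi^{-1}\in\mathcal A(r).$$

For $A=\mathsf A(h,\lambda)$ we have $\partial_\theta h=\lambda\Psi^*(\mathrm ixA+(\mathrm ixA)^*)\Psi$. Therefore the convex condition
$$-M\lambda h\le\partial_\theta h\le M\lambda h\tag{5}$$
is equivalent to $\|\mathrm ixA+(\mathrm ixA)^*\|\le M$ on the circle. Taking positive Fourier coefficients shows that (5) forces $A$ into the compact set
$$\mathcal K=\Bigl\{\sum_{k\ge0}A_kx^k:\|A_k\|\le Mr^{-k-1}\Bigr\}\subset\mathcal A(r).$$
Put $\mathcal K_f=\mathcal K\cap\mathcal A_f(r)$.

For $F\in Y$ and $\lambda\ge1$, let $h_{F,\lambda}$ be the convolution of $\theta\mapsto e^{2\lambda H_F(re^{\mathrm i\theta})}$ with $\lambda\chi(\lambda\theta)$. Here $\chi$ is a fixed smooth probability density supported in $[-1,1]$.

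The circle splits into finitely many arcs on which the order of the $\mathrm{Re}\,q_i$ is constant. On each arc $H_F$ has constant eigenvectors. So $e^{2\lambda H_F}$ is continuous, piecewise smooth, and satisfies (5) with $M$ independent of $F$ and $\lambda$. Consequently $h_{F,\lambda}$ satisfies (5), and $d(h_{F,\lambda}^{1/2},e^{\lambda H_F})\le M$.

**Lemma 3.** *Let $(F,\lambda)$ be moderate. Suppose $h=\Psi^*\Psi$ satisfies (5), and $d(h^{1/2},e^{\lambda H_F})=o(\lambda)$ uniformly on $|x|=r$. Then:*

1. *$d(\Psi,e^{\lambda H_F})=o(\lambda)$ uniformly on $\overline D_r$.*
2. *Every limit point of $\mathsf A(h,\lambda)$ lies in $\mathcal K_f$.*

*Proof.* (1) Let $m$ be either $\lambda^{-1}\log\|\Psi e^{-\lambda H_F}\|$ or $\lambda^{-1}\log\|e^{\lambda H_F}\Psi^{-1}\|$. We must show that $\max m\le o(1)$.

The logarithm of the norm of a holomorphic matrix is subharmonic. By (2), on each $S_j$ the function $m$ is therefore within $o(1)$ of a subharmonic function.

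Fix $\epsilon>0$ and choose $\rho<r$ with $|q_i|\le\epsilon\rho/8$ on $\overline D_\rho$. Put $\varphi(x)=|x|+|x|^2$, and let $x_0$ maximize $m+\epsilon\varphi$ on $\overline D_r$.

Suppose $|x_0|\le\rho/2$. On $\overline D_\rho$, the function $m$ is within $\epsilon\rho/8$ of the subharmonic function $\lambda^{-1}\log\|\Psi^{\pm1}\|$. So some $x$ with $|x|=\rho$ has $m(x)\ge m(x_0)-\epsilon\rho/4$. But $\varphi(x)-\varphi(x_0)\ge\rho/2$, which contradicts maximality.

Hence $|x_0|>\rho/2$. For a fixed small $\sigma>0$, the disc $B$ of radius $\sigma$ about $x_0$ lies in one sector. Let $\ell$ be the affine function tangent to $\varphi$ at $x_0$, so that $\varphi-\ell\ge|x-x_0|^2$. By the maximum principle, some $x\in\partial(B\cap D_r)$ satisfies
$$m(x)+\epsilon\ell(x)\ge m(x_0)+\epsilon\varphi(x_0)-o(1).$$
For large $\lambda$, maximality of $x_0$ excludes $|x-x_0|=\sigma$. So $|x|=r$, where $m\le o(1)$. This gives $\max m\le\epsilon\varphi(r)+o(1)$, and $\epsilon$ is arbitrary.

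(2) Pass to a subsequence with $A=\mathsf A(h,\lambda)\to A_\infty$. Fix $x_0$ in the interior of $S_j\cap D_r$, and take adapted matrices $g$ with $|g|=o(\lambda)$. The vector $v=e^{-\lambda q_i}\Psi g^{-1}e_i$ satisfies
$$v'=\lambda(A-y_i)v.$$
By part (1) and estimate (2), $\log\|v\|=o(\lambda)$ uniformly on a small closed disc about $x_0$.

Fix $\epsilon>0$, and let $x_*$ maximize $\|v(x)\|e^{-\epsilon\lambda|x-x_0|}$ on that disc. Then $x_*\to x_0$ and $\|v(x)\|\le\|v(x_*)\|e^{\epsilon\lambda|x-x_*|}$. Cauchy's estimate on a circle of radius $1/(\epsilon\lambda)$ gives $\|v'(x_*)\|\le e\,\epsilon\lambda\|v(x_*)\|$.

So the smallest singular value of $A_\infty(x_0)-y_i(x_0)$ is at most $e\,\epsilon$, for every $\epsilon$. Each of the $n$ distinct numbers $y_i(x_0)$ is therefore an eigenvalue of $A_\infty(x_0)$. ∎

## 5. Proof of Theorem A

Let $r$ be given by Lemma 2 for $R=R_0$, and put $r_*=r/3$.

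### 5.1. A compact space of matrices

In this subsection, rescale $x$ so that $r_*=1$. Parametrize the branches by $x=t_\alpha^{n_\alpha}$, and put $\mathcal H=\bigoplus_\alpha\mathbb C[t_\alpha^{\pm1}]$.

For a row vector $v$ of $n$ functions on the branches, let $V(x)$ be the matrix whose rows are the values of $v$ at the $n$ points above $x$. Call $v\in\mathcal H^n$ a *unitary frame* if $V(x)$ is unitary for $|x|=1$. The functions $n_\alpha^{-1/2}t_\alpha^k$, for $0\le k<n_\alpha$, form one such frame; call its matrix $V_0$. All others have the form $V=V_0g$, with $g$ a Laurent polynomial loop in $U(n)$.

By [PS, §8.3], taking the $\mathbb C[[x]]$-span makes the unitary frames a trivial principal $U(n)$-bundle over the affine Grassmannian. Let $\widetilde Z$ be the part over $\mathrm{Gr}_f$, the set of lattices stable under $y$. For $v\in\widetilde Z$, the equation $yv=vA$ defines
$$A=V^{-1}Q'V\in\mathcal A_f(2R_0).$$
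Let $Z$ be the set of these matrices.

Two frames give the same $A$ exactly when they differ by a factor $c_\alpha t_\alpha^{k_\alpha}$ on each branch, with $|c_\alpha|=1$. After translation by $\mathbb Z^\nu$, every fractional ideal lies between the conductor and the normalization. So $Z$ is the image of a compact semialgebraic set of loops $g$ of bounded degree under
$$g\mapsto g^{-1}(V_0^{-1}Q'V_0)g.$$
This map is real polynomial, with values in a finite-dimensional representation of $U(n)$. Hence $Z$ is compact and semialgebraic, and
$$Z\cong\widetilde Z/(U(1)\times\mathbb Z)^\nu.\tag{6}$$
Being compact, semialgebraic and invariant, $Z$ is an equivariant neighbourhood retract of that representation [Sc].

**Lemma 4.** *There is a retraction $\pi:\mathcal A_f(r)\to Z$ which, as a map to $\mathcal A_f(r_*)$, is homotopic to restriction.*

*Proof.* Let $A\in\mathcal A_f(r)$. On the normalization of each branch, the left eigenlines of $A$ extend across the origin to a holomorphic line bundle. Choose a nowhere vanishing section $v$. Multiplying by the exponential of a holomorphic function, we may assume $\|v\|=1$ above $|x|=r_*$.

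The loop $h_A=V^*V$ on this circle is the sum of the orthogonal projectors determined by the eigenlines. It is independent of choices and continuous in $A$. Factor
$$(1-t)+th_A=P_t^*P_t$$
as in §4, and put $A_t=P_tAP_t^{-1}$. Then $A_0=A$.

The loop $V_0^{-1}VP_1^{-1}$ is unitary. It and its inverse extend meromorphically to the disc, with poles only at $0$. By reflection it is a Laurent polynomial. So $vP_1^{-1}$ is a unitary frame, and $A_1\in Z$. Put $\pi(A)=A_1$. If $A\in Z$, then $h_A=1$ and $\pi(A)=A$. ∎

### 5.2. The equivalence

Enlarge $M$ so that (5) also holds for $h=\Psi_A^*\Psi_A$ whenever $A\in Z$. Then $Z\subset\mathcal K_f$.

Write $\mathsf S'_\lambda=\mathsf S_{r_*/2,\lambda}$. By Lemma 2 there is $\lambda_1\ge1$ such that $\mathsf S'_\lambda$ is defined, for all $\lambda\ge\lambda_1$, on a fixed neighbourhood of the compact set $\{A_t:A\in\mathcal K_f,\ 0\le t\le1\}$.

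Both $Z$ and $Y$ are equivariant neighbourhood retracts. So maps and homotopies into them extend from closed sets to neighbourhoods, by Tietze's theorem and averaging. Using Lemma 4, choose an invariant neighbourhood $\mathcal N$ of $\mathcal K_f$ in $\mathcal K$ on which $\mathsf S'_\lambda$ is defined for $\lambda\ge\lambda_1$, such that $\pi$ extends from $\mathcal K_f$ to a map $\pi:\mathcal N\to Z$ and
$$\mathsf S'_{\lambda_1}\circ\pi\simeq\mathsf S'_{\lambda_1}\quad\text{on }\mathcal N.\tag{7}$$

For a large constant $L\ge\lambda_1$, put $\lambda(F)=L(1+\mu(F))$. Any sequence with $\lambda\ge\lambda(F)$ and $L\to\infty$ is moderate. So by Lemma 3, once $L$ is large,
$$\mathsf A(h_{F,\lambda},\lambda)\in\mathcal N\quad\text{whenever }\lambda\ge\lambda(F).\tag{8}$$
Define $\Phi:Y\to\mathcal N$ by $\Phi(F)=\mathsf A(h_{F,\lambda(F)},\lambda(F))$. We show that $\pi\Phi:Y\to Z$ has a left and a right homotopy inverse.

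**Left inverse.** By (7), and by moving the parameter from $\lambda_1$ to $\lambda(F)$, the map $\mathsf S'_{\lambda_1}\pi\Phi$ is homotopic to
$$F\mapsto\mathsf S'_{\lambda(F)}(\Phi(F)).$$
Write $\lambda=\lambda(F)$, $h_{F,\lambda}=\Psi^*\Psi$ and $P=\Psi(0)$. Then $\Psi_{\Phi(F)}=\Psi P^{-1}$.

Along any sequence with $L\to\infty$, choose $g_j$ adapted to $F$ with $|g_j|=o(\lambda)$. Lemma 3 and (2) give $|P|=o(\lambda)$ and
$$d(\Psi P^{-1},e^{\lambda Q}g_jP^{-1})=o(\lambda)\quad\text{on }S_j\cap\overline D_r.$$
The matrices $g_jP^{-1}$ are adapted to $PF$, so $(PF,\lambda)$ is moderate. By (4), the singular flags used to define $\mathsf S'_\lambda(\Phi(F))$ are exponentially close to $PF$. By (1), the segment joining these two tuples eventually lies in $\mathcal T$.

For $L$ large this therefore holds for all $F$ at once; fix such an $L$. Projecting the segment to $Y$ gives a homotopy to $F\mapsto PF$. Since $P$ is positive definite, the path $P^tF$ continues it to the identity.

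**Right inverse.** Take $\lambda$ large. For $A\in Z$ put $F=\mathsf S_{R_0,\lambda}(A)$, and on $|x|=r$ put
$$h_t=(1-t)\Psi_A^*\Psi_A+t\,h_{F,\lambda}.$$
By Lemma 2 and compactness of $Z$, we have $\mu(F)=o(\lambda)$ uniformly in $A$. In particular $\lambda\ge\lambda(F)$ for large $\lambda$.

Both $h_0$ and $h_1$ satisfy the hypotheses of Lemma 3. These hypotheses are convex in $h$, so every $h_t$ satisfies them. Thus $\mathsf A(h_t,\lambda)\in\mathcal N$ for all $A$ and $t$, once $\lambda$ is large.

This path runs from $A$ to $\mathsf A(h_{F,\lambda},\lambda)$. By (8), lowering the parameter to $\lambda(F)$ continues it inside $\mathcal N$ to $\Phi(F)$. Applying $\pi$ gives $\mathrm{id}_Z\simeq\pi\Phi\,\mathsf S_{R_0,\lambda}$.

So $Y$ and $Z$ are $U(n)$-equivariantly homotopy equivalent. By (6), the homotopy quotient of $Z$ by $U(n)$ is that of $J$ by $U(1)^\nu$. This proves the general statement of Theorem A.

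### 5.3. The unibranch case

From now on $C$ is unibranch, so $w$ is an $n$-cycle. By (6), $Z\cong J\times PU(n)$.

Fix the two opposite flags at the ends of the last $\Delta$ to be the standard and antistandard flags. This gives $Y=PGL_n\times^T\mathcal R$, where $T$ is the diagonal torus. Here $\mathcal R$ is the braid variety of $\beta\Delta$, which is smooth and affine of dimension $\ell(\beta)=2\delta+n-1$ [CGGS].

A common adapted basis identifies the graded lines of consecutive flags, independently of the basis. Going once round the chain therefore gives a monomial matrix of fixed determinant, whose underlying permutation is a fixed $n$-cycle. The torus $T$ acts simply transitively on such matrices by conjugation. Hence
$$\mathcal R\cong X\times T,\qquad Y\cong X\times PGL_n.\tag{9}$$
Therefore $X\simeq Y/PU(n)\simeq Z/PU(n)=J$. ∎

## 6. Proof of Theorem B

Let $\overline C$ be a rational projective curve whose only singularity is $C$. Its compactified Jacobian is homeomorphic to $J$ [Be], and this defines the perverse filtration on $H^*(J)$. We use four known results.

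**(I) The Macdonald formula** [MY, MS]. Put $\mathcal G(q,t)=\sum q^{2k}t^i\dim\mathrm{Gr}^P_kH^i(J)$. Then
$$\sum_{l,i}q^{2l}t^i\dim H^i(\overline C^{[l]})=\frac{\mathcal G(q,t)}{(1-q^2)(1-q^2t^2)}.$$
Also $\mathrm{Gr}^P_kH^i=0$ for $k>i$. By relative hard Lefschetz, an ample class $\Theta$ gives isomorphisms $\Theta^m:\mathrm{Gr}^P_{\delta-m}H^i\to\mathrm{Gr}^P_{\delta+m}H^{i+2m}$.

**(II) Splitting** [MD, Theorem 5.6]. For an integral projective locally planar curve, the cohomology of the compactified Jacobian is a bigraded algebra whose second grading splits the perverse filtration. (This implies [MY, Conjecture 2.17], a proof of which was announced earlier in [Yu].)

**(III) Curious hard Lefschetz** [GLSS, §10.1]; see also [Me]. Consider a braid variety, multiplied by $\mathbb C^*$ if necessary so that its dimension is an even number $2e$. Its cohomology is the direct sum of the spaces $H^{i,k}=W_{2k}H^i\cap F^kH^i$, where $F^\bullet$ is the Hodge filtration. Some $\omega\in H^{2,2}$ gives isomorphisms $\omega^m:H^{i,e-m}\to H^{i+2m,e+m}$.

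**(IV) Knot homology** [Tr, Corollary 4], [GHMN]; see also [CGGS, Theorem 4.22]. The weight-graded equivariant Borel–Moore homology of $Y(\beta\Delta^2)$ computes the lowest $a$-degree Khovanov–Rozansky homology of the closure of $\beta$. After Poincaré duality and the symmetry in (III), this reads
$$\mathcal P_K^{\min}(q,t)=q^{-2\delta}\sum_{k,i}q^{2k}t^i\dim\mathrm{Gr}^W_{2k}H^i(X).$$

We first pass from $\overline C$ to the punctual Hilbert schemes.

**Lemma 5.** $\mathcal G(q,t)=(1-q^2)\sum_{l,i}q^{2l}t^i\dim H^i(C^{[l]})$.

*Proof.* The smooth locus of $\overline C$ is $\mathbb A^1$. Let $T_{l,j}\subset\overline C^{[l]}$ be the closed set of subschemes with length at most $j$ on $\mathbb A^1$. Then
$$T_{l,j}\setminus T_{l,j-1}=C^{[l-j]}\times\mathrm{Sym}^j\mathbb A^1=C^{[l-j]}\times\mathbb A^j.$$
We claim that restriction from $T_{l,j}$ to this stratum is surjective in Borel–Moore homology. This is clear for $j=0$.

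For the inductive step, use Rennemo's creation operator [Re]. It is refined Gysin pullback to the nested Hilbert scheme, followed by proper pushforward. The pullback is defined in a deformation of $\overline C$ for which the relative Hilbert and nested Hilbert schemes are smooth.

Refined pullback respects supports and open restriction. So the operator maps $H_*(T_{l,j})$ to $H_{*+2}(T_{l+1,j+1})$. Over the open strata it is pullback and pushforward along
$$\mathrm{Sym}^j\mathbb A^1\leftarrow\mathrm{Sym}^j\mathbb A^1\times\mathbb A^1\to\mathrm{Sym}^{j+1}\mathbb A^1.$$
It therefore sends $\alpha\times[\mathbb A^j]$ to $(j+1)\,\alpha\times[\mathbb A^{j+1}]$, which proves the claim.

The long exact sequences thus split, and $H_i(\overline C^{[l]})\cong\bigoplus_jH_{i-2j}(C^{[l-j]})$. Now apply (I). ∎

The spaces $C^{[0]}$ and $C^{[1]}$ are points, and $C^{[2]}$ is $\mathbb P^1$. So $\mathcal G=1+q^4t^2+O(q^6)$. Since $\mathrm{Gr}^P_kH^i=0$ for $k>i$, we get $H^1(J)=0$, and $H^2(J)$ is a line of perversity $2$. By Theorem A, $H^1(X)=0$ and $\dim H^2(X)=1$.

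By (9), statement (III) applies to $X\times T'$ for a torus $T'$ of even dimension $2e'$. Since $H^1(X)=0$, we can write $\omega=\omega_X+\omega_{T'}$. Decompose $H^*(X)$ into bihomogeneous Jordan strings for $\omega_X$.

The tensor product of a string with $H^*(T')$ is a direct summand for the action of $\omega$. So its $k$-degrees are symmetric about $\delta+e'$. Those of $H^*(T')$ are symmetric about $e'$, so every string is centred at $\delta$. Thus $\omega_X$ satisfies hard Lefschetz for the $k$-grading of $H^*(X)$, with centre $\delta$.

Identify the rings $H^*(J)$ and $H^*(X)$ by Theorem A. This ring has two multiplicative $k$-gradings: one from (II), which splits $P$, and one from (III), which splits $W$. The line $H^2$ has $k=2$ in both. A generator of it is proportional to both $\Theta$ and $\omega_X$, so it satisfies hard Lefschetz with centre $\delta$ for both gradings.

For either grading, the decreasing filtration by degrees $\ge k$ is therefore the monodromy filtration of the same nilpotent operator. That filtration is unique. So both $\mathrm{Gr}^P$ and $\mathrm{Gr}^W$ are isomorphic to its associated graded ring. This proves the first assertion of Theorem B. The formula follows from (IV) and Lemma 5. ∎

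## 7. Proof of Theorem C

A *twisted loop* is a continuous map $V:\mathbb R\to GL_n$ with $V(\theta+2\pi)=wV(\theta)$. A family of twisted loops over a connected space $S$ gives a map $V_0^{-1}V:S\times S^1\to GL_n$. For $2\le k\le n$, pull back the primitive generator $p_k\in H^{2k-1}(GL_n)$ and integrate over $S^1$. Call the result $\eta_k(V)\in H^{2k-2}(S)$.

This class depends only on the homotopy class of the family of lines spanned by the rows of $V$. Indeed, a rescaling of the rows is a map $S\times\widetilde S^1\to\mathbb C^*$, where $\widetilde S^1$ is the connected $n$-fold cover of the circle. It is homotopic to a product of functions on the two factors. Neither factor changes $\eta_k$, because $p_k$ is primitive.

A section of the bundle of unitary frames gives classes $\eta_k\in H^{2k-2}(J)$. The universal bundle on $J\times\mathbb P^1$ is obtained by clutching with these loops. So, up to nonzero constants, the $\eta_k$ are the Künneth components of its Chern classes that are denoted $e_k$ in [OY].

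The following holds for every unibranch $C$. The weight computation adapts an idea of Shende [Sh].

**Lemma 6.** *Under Theorem A, $\eta_k\in W_{2k}\cap F^k$.*

*Proof.* Choose a scalar $\zeta$ with $\det(\zeta w)=1$. Let $\widetilde Y$ be the variety of sequences $g_j\in SL_n$ such that $g_{j+N}=\zeta wg_j$ and each $g_{j+1}g_j^{-1}$ is unipotent upper triangular for $<_j$. Such a sequence is adapted to a unique $F\in Y$. By the argument for (9), $\widetilde Y$ is a bundle of affine spaces over a finite cover of $Y$. Hence $H^*(X)\to H^*(\widetilde Y)$ is injective.

Define $V(\theta)$ to be $g_j$ between $\phi_{j-1}$ and $\phi_j$, interpolated linearly on a short arc about each $\phi_j$. After multiplication by $\zeta^{-\theta/2\pi}$, this is a family of twisted loops.

Close up the polygon $g_1,\dots,g_{N+1}$ using a fixed polynomial path from $\zeta w$ to $1$ in $SL_n$. This gives an algebraic map $\widetilde Y\times\Gamma\to SL_n$, where $\Gamma$ is a cycle of affine lines. The class $\eta_k(V)$ is the Künneth component along $H^1(\Gamma)$ of the pullback of $p_k$. Since $p_k$ has Hodge type $(k,k)$ and $H^1(\Gamma)$ has type $(0,0)$, we get $\eta_k(V)\in W_{2k}\cap F^k$.

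Morphisms of mixed Hodge structures are strict. So it remains to identify $\eta_k(V)$ with the pullback of $\eta_k$. It suffices to do this over compact subsets of $\widetilde Y$. There we may replace $\Phi(F)$ by $A=\mathsf A(h_{F,\lambda},\lambda)$ for a single large $\lambda$. Write $h_{F,\lambda}=\Psi^*\Psi$.

By Lemma 3, $A$ approaches $\mathcal K_f$. By Lemma 4, the left eigenlines of $A$ on $|x|=r_*$ are therefore homotopic to those of $\pi(A)$. We claim that they are also uniformly close to the row lines of $V\Psi^{-1}$.

Pass to a subsequence on which $A$ converges, and apply (3) with $R=r/2$. This gives $\Psi=Ge^{\lambda\widetilde Q}g$. On the part of the hexagon in $S_j$, the matrix
$$B=e^{\lambda Q}g_j\Psi^{-1}G=e^{\lambda Q}g_jg^{-1}e^{-\lambda\widetilde Q}$$
satisfies $|B|=o(\lambda)$, by Lemma 3.

An off-diagonal entry of $B$ is a constant times $e^{\lambda(q_i-\tilde q_l)}$. The function $\mathrm{Re}(q_i-q_l)$ has no local maximum, so this entry is exponentially small on compact subsets of the interior. The diagonal entries then have modulus $e^{o(\lambda)}$. Hence the row lines of $g_j\Psi^{-1}$ approach those of $G^{-1}$, which approach the left eigenlines.

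On the interpolation arcs, $B$ is multiplied on the left by a matrix exponentially close to $1$, so the same conclusion holds. This proves the claim.

Finally, $\Psi$ extends over the disc and $\Psi(0)$ is positive definite. So the family $V\Psi^{-1}$ is homotopic to $V$. ∎

Now let $f=y^n-x^m$. Oblomkov and Yun prove that the $\eta_k$ generate $H^*(J)$, that $P$ is multiplicative, and that $P$ is the Chern filtration [OY, §1.1]. In particular $\eta_k\in P_k$.

By Lemma 6, a monomial $\eta_{k_1}\cdots\eta_{k_s}$ with $\sum k_i=k$ lies in $W_{2k}\cap F^k$. These subspaces form a direct sum, and the monomials span. So $W_{2k}$ is spanned by the monomials with $\sum k_i\le k$, and hence $W_{2k}\subset P_k$.

By the two hard Lefschetz properties, the graded dimensions of both filtrations are symmetric about $\delta$. The inclusion is therefore an equality, as observed in [Me]. This argument does not use (II).

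It remains to treat the cyclic shift. Put $\zeta=e^{2\pi\mathrm i/(n+m)}$. The rotation $x\mapsto\zeta x$ permutes the $q_i$. The $n+m$ points of a configuration in $X^\circ_{n,n+m}$ are the successive one-dimensional steps of the flags, so this rotation induces the cyclic shift.

Choose the sectors to be invariant under the rotation. Then all of §5 is also equivariant for it, with the rotation acting on matrices by $A(x)\mapsto\zeta A(\zeta x)$. On $Z$ this map is part of the circle action
$$A(x)\mapsto u^{-m}A(u^nx),\qquad|u|=1;$$
take $u$ with $u^{n+m}=1$ and $u^n=\zeta$. The circle action commutes with $U(n)$. So the induced map on $J$ is homotopic to the identity, and hence so is the cyclic shift of $X^\circ_{n,n+m}$. ∎

## References

- [BBMY] R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, Z. Yun, *Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers*, arXiv:2209.14695.
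- [BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
- [Be] A. Beauville, *Counting rational curves on K3 surfaces*, Duke Math. J. 97 (1999).
- [CGGS] R. Casals, E. Gorsky, M. Gorsky, J. Simental, *Positroid links and braid varieties*, arXiv:2105.13948.
- [CGHM] C. Caprau, N. González, M. Hogancamp, M. Mazin, *Khovanov–Rozansky homology of Coxeter knots and Schröder polynomials for paths under any line*, preprint, 2024.
- [Do] S. Donaldson, *Boundary value problems for Yang–Mills fields*, J. Geom. Phys. 8 (1992).
- [GHMN] E. Gorsky, M. Hogancamp, A. Mellit, K. Nakagane, *Serre duality for Khovanov–Rozansky homology*, Selecta Math. 25 (2019).
- [GKS] E. Gorsky, O. Kivinen, J. Simental, *Algebra and geometry of link homology*, arXiv:2108.10356.
- [GL] P. Galashin, T. Lam, *Positroids, knots, and q,t-Catalan numbers*, arXiv:2012.09745.
- [GLSS] P. Galashin, T. Lam, M. Sherman-Bennett, D. Speyer, *Braid variety cluster structures, I: 3D plabic graphs*, arXiv:2210.04778.
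- [KNPS] L. Katzarkov, A. Noll, P. Pandit, C. Simpson, *Harmonic maps to buildings and singular perturbation theory*, Comm. Math. Phys. 336 (2015).
- [KT] O. Kivinen, M.-T. Trinh, *The Hilb-vs-Quot conjecture*, preprint, 2023.
- [Ma] D. Maulik, *Stable pairs and the HOMFLY polynomial*, Invent. Math. 204 (2016).
- [MD] *Multiplicative decomposition theorem via deformation quantizations*, arXiv:2612.10076.
- [Me] A. Mellit, *Cell decompositions of character varieties*, arXiv:1905.10685.
- [MS] L. Migliorini, V. Shende, *A support theorem for Hilbert schemes of planar curves*, J. Eur. Math. Soc. 15 (2013).
- [MY] D. Maulik, Z. Yun, *Macdonald formula for curves with planar singularities*, J. Reine Angew. Math. 694 (2014).
- [OF] *Opposite filtrations on the parabolic compactified Jacobian*, arXiv:2611.26789.
- [ORS] A. Oblomkov, J. Rasmussen, V. Shende, *The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link*, Geom. Topol. 22 (2018).
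- [OY] A. Oblomkov, Z. Yun, *The cohomology ring of certain compactified Jacobians*, arXiv:1710.05391.
- [PS] A. Pressley, G. Segal, *Loop Groups*, Oxford, 1986.
- [Re] J. Rennemo, *Homology of Hilbert schemes of points on a locally planar curve*, J. Eur. Math. Soc. 20 (2018).
- [Sc] G. Schwarz, *The topology of algebraic quotients*, in Progr. Math. 80, Birkhäuser, 1989.
- [Sh] V. Shende, *The weights of the tautological classes of character varieties*, IMRN 2017.
- [STWZ] V. Shende, D. Treumann, H. Williams, E. Zaslow, *Cluster varieties from Legendrian knots*, Duke Math. J. 168 (2019).
- [STZ] V. Shende, D. Treumann, E. Zaslow, *Legendrian knots and constructible sheaves*, Invent. Math. 207 (2017).
- [Tr] M.-T. Trinh, *From the Hecke category to the unipotent locus*, arXiv:2106.07444.
- [Yu] Y. Yuan, *Lefschetz filtration and perverse filtration on the compactified Jacobian*, arXiv:2603.07193.
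- [YW] C. Yost-Wolff, *Point count of the top-dimensional open positroid variety*, arXiv:2602.15316.
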